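\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bv}[1]{\mathbf{#1}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Mul}{\mathsf{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\rev}{rev}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\title{Exact Spectral Histograms: The Characteristic Polynomial\\ of a Black Box Matrix in Nearly Quadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wiedemann's method finds the rank, determinant and minimal polynomial of a sparse $n\times n$ matrix in $\tilde O(n^2)$ field operations. For the characteristic polynomial, the known algorithms are slower by a polynomial factor. Closing this gap is Open Problem 3 on Kaltofen's list of challenges in symbolic computation (2000).

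We remove the polynomial factor. Over a field of characteristic zero or greater than $n$, our Monte Carlo algorithm computes the characteristic polynomial of any matrix from $O(n\log n/\log\log n)$ matrix-vector products, with $O(n^2\log^2 n)$ further operations and $O(n)$ storage. Over every finite field $\F_q$ we obtain $\tilde O(n)$ products, $\tilde O(n^2\log q)$ operations and $\tilde O(n)$ storage. For sparse matrices this improves on both the $\tilde O(n^{2.5})$ bound of Villard and the $n^{2.25+o(1)}$ bound given by fast matrix multiplication. The number of products is optimal up to logarithmic factors over finite fields.

We view the characteristic polynomial as an exact histogram of the spectrum. Following the plan that Musco, Netrapalli, Sidford, Ubaru and Woodruff use for approximate histograms, we deflate the matrix and then count eigenvalues through traces of low-degree polynomials. The new tool is \emph{delayed deflation}, a low-rank perturbation that splits repeated eigenvalues but leaves the low-order traces exactly unchanged.
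\end{abstract}

\section{Introduction}

Let $\bv A\in\K^{n\times n}$ be a matrix over a field $\K$, available through a black box that maps $\bv x$ to $\bv{Ax}$. This model covers sparse matrices, structured matrices, and their sums and products. Its basic algorithm, due to Wiedemann \cite{Wie86}, finds the minimal polynomial of $\bv A$. Combined with random preconditioners, it also solves linear systems and computes ranks and determinants \cite{Wie86,KS91,CEK02}. Over a large enough field, each of these tasks takes
\begin{equation}\label{eq:budget}
O(n)\text{ products},\qquad \tilde O(n^2)\text{ further operations},\qquad O(n)\text{ storage}.
\end{equation}

The characteristic polynomial $\chi_{\bv A}(z)=\det(z\bv I-\bv A)$ is missing from this list. The minimal polynomial tells us which eigenvalues occur, but not how often. The usual preconditioners make the eigenvalues distinct, and in doing so they change the polynomial that we want. Kaltofen \cite[Open Problem 3]{Kal00} asked whether $\chi_{\bv A}$ can be computed with the resources \eqref{eq:budget}, Monte Carlo algorithms being allowed. To our knowledge, no $n^{2+o(1)}$ algorithm was known even for matrices with $O(n)$ nonzero entries and with unlimited storage.

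\subsection{Our Contributions}

\paragraph{Upper Bounds:}
We show that $o(\log n)$ minimal polynomial computations, on matrices of dimension at most $5n$, determine $\chi_{\bv A}$. We assume nothing about $\bv A$, and we never multiply by its transpose.

\begin{theorem}[Zero or Large Characteristic]\label{thm:main}
Let $\K$ have characteristic $0$ or greater than $n$. Let $\delta\in(0,1)$, and suppose that we can sample uniformly from a finite set $S\subseteq\K$ with $|S|\ge Cn^2\log n/\delta$, where $C$ is an absolute constant. For every $\bv A\in\K^{n\times n}$, Algorithm \ref{alg:main} returns $\chi_{\bv A}$ with probability at least $1-\delta$. It uses
\[
O\!\left(\frac{n\log n}{\log\log n}\right)\text{ products with }\bv A,\qquad O(n^2\log^2n)\text{ further operations},\qquad O(n)\text{ storage}.
\]
\end{theorem}

The algorithm uses only field operations and zero tests. If a field of characteristic greater than $n$ is too small to contain $S$, an extension of constant degree suffices for $\delta=1/n$. For finite fields we can drop the condition on the characteristic.

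\begin{theorem}[All Finite Fields]\label{thm:finite}
There is an algorithm that, for every prime power $q$ and every $\bv A\in\F_q^{n\times n}$, returns $\chi_{\bv A}$ with probability at least $1-1/n$. It uses $O(n\log^4n)$ products with $\bv A$, $\tilde O(n^2\log q)$ further operations, and $\tilde O(n)$ storage.
\end{theorem}

These theorems solve Kaltofen's problem up to logarithmic factors for all fields of characteristic zero and all finite fields. Table \ref{tab} compares them with earlier bounds. They fall short of the literal statement of the problem in two ways. First, Theorem \ref{thm:main} meets the operation and storage bounds in \eqref{eq:budget}, but it exceeds the bound on products by a factor $\log n/\log\log n$. This factor is absorbed by the $\tilde O(n^2)$ term whenever a product costs $\tilde O(n)$. Second, we do not treat infinite fields whose characteristic lies between $2$ and $n$.

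\begin{table}[t]
\centering\small
\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Method}&\textbf{Products}&\textbf{Further operations}&\textbf{Total if $\nnz(\bv A)=\tilde O(n)$}\\\hline
Dense \cite{Kel85,NP21}&$n$&$n^{\omega+o(1)}$&$n^{2.25+o(1)}$\\\hline
Eberly \cite{Ebe00}&$\tilde O(n)$&$\tilde O(n^3)$&$\tilde O(n^3)$\\\hline
Villard \cite{Vil00}&$\tilde O(n^{1.5})$&$\tilde O(n^{2.5})$&$\tilde O(n^{2.5})$\\\hline
Theorems \ref{thm:main}, \ref{thm:finite}&$\tilde O(n)$&$\tilde O(n^2)$&$\tilde O(n^2)$\\\hline
\end{tabular}
\caption{Worst case costs of computing $\chi_{\bv A}$, with factors of $\log q$ omitted. The first row uses the bound $\omega\le 9/4$ on the matrix multiplication exponent \cite{Ope26,ABZ26}. Our algorithms do not use fast matrix multiplication.}\label{tab}
\end{table}

\paragraph{Lower Bound:}
A folklore argument shows that $n$ products are necessary over finite fields, even to compute the trace. We include it in Section \ref{sec:apps}, along with applications to sparse matrices and graphs.

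\subsection{Related Work on Characteristic Polynomials}

The closest work is Villard's \cite{Vil00}. He shows that adding a random rank $k$ matrix, built from Toeplitz factors, exposes the $(k+1)$st invariant factor of $\bv A$ in the minimal polynomial. Binary search then finds the entire Frobenius form with $O(\log n)$ Wiedemann runs for each distinct invariant factor. There can be $\Theta(\sqrt n)$ of these. Lemma \ref{lem:deflate} below extends his perturbation theorem.

Eberly \cite{Ebe00} needs only about $n$ products, but spends about $n^2$ further operations on each nonconstant invariant factor. Block versions of Wiedemann's method with block size $s$ yield the first $s$ invariant factors together \cite{KV04}. They store $ns$ field elements and do dense linear algebra on $s\times s$ polynomial matrices, which is too expensive when $s$ is large. Dumas, Pernet and Saunders \cite{DPS09} give adaptive methods for the multiplicities of the irreducible factors. One of them takes discrete logarithms of values of $\chi_{\bv A}$, each value costing a determinant computation. We borrow this use of logarithms in Section \ref{sec:finite}.

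Our overall plan comes from numerical computation. Musco, Netrapalli, Sidford, Ubaru and Woodruff \cite{MNSUW18} approximate the singular value histogram of a real matrix faster than matrix multiplication; see \cite{DS25} for later improvements. They split the spectrum into geometric windows, obtain the count in each window from a trace, and use deflation to lower the degree of the polynomials involved. Their trace estimators and solvers need norms and give approximate answers, so we replace each of them with an exact tool.

The bordered matrix in Section \ref{sec:windows} is, in the language of control theory, the system matrix of a plant under dynamic output feedback \cite{Ros70}. Making a system cyclic by feedback is a classical device in that field \cite{BP70}. Our random diagonal scaling is modeled on the preconditioners of \cite{Wie86,CEK02}.

\subsection{Algorithmic Approach}

\paragraph{Multiplicities via Traces:}
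If $\bv A$ has distinct eigenvalues $\lambda_1,\dots,\lambda_D$ with multiplicities $m_1,\dots,m_D$, then $\tr(\bv A^k)=\sum_jm_j\lambda_j^k$. In characteristic zero the first $2D$ traces therefore determine $\chi_{\bv A}$. Computing them from the standard basis vectors costs $\Theta(nD)$ products, which is affordable only for very small $D$.

\paragraph{Deflation and the $\sqrt n$ Barrier:}
Write $\chi_{\bv A}=f_1f_2\cdots f_n$ as the product of its invariant factors, where $f_1$ is the minimal polynomial and $f_{i+1}$ divides $f_i$. Then
\begin{equation}\label{eq:markov}
\deg f_{s+1}\le \frac{n}{s+1}.
\end{equation}
Once the first $s$ invariant factors have been removed, fewer than $n/s$ distinct eigenvalues remain, and $O(n/s)$ traces suffice. This is the counterpart of the bound $\sigma_{s+1}\le\|\bv A\|_1/s$ behind deflation in \cite{MNSUW18}, and it runs into the same barrier. Removing factors one at a time costs $\Theta(ns)$ products and the traces cost $\Theta(n^2/s)$. The best balance is $n^{1.5}$.

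\paragraph{Delayed Deflation:}
A random perturbation $\bv A+\bv{UV}^T$ of rank $s-1$ splits the eigenvalues in the first $s$ invariant factors all at once, so that a single minimal polynomial sees every one of them. But it also moves them, and their traces are lost. We apply the perturbation with a delay. Instead of iterating $\bv x_{t+1}=(\bv A+\bv{UV}^T)\bv x_t$, we iterate
\[
\bv x_{t+1}=\bv A\bv x_t+\bv{UV}^T\bv x_{t-d}.
\]
This is a linear system of dimension $n+(s-1)d$, since only the last $d$ vectors $\bv V^T\bv x_t$ must be kept. It splits eigenvalues just as well. However, a closed walk that uses the perturbation now has length more than $d$, so the first $d$ traces do not change. One Wiedemann run, of length $O(n+sd)$, gives the first $d$ power sums of the roots of $f_1\cdots f_s$.

\paragraph{From Windows to the Histogram:}
We can afford $d=O(n/s)$. This is far too few power sums to determine $f_1\cdots f_s$. Subtracting the results for $s$ and $2s$, however, gives the power sums of the \emph{window} $f_{s+1}\cdots f_{2s}$. By \eqref{eq:markov}, this window has fewer than $n/s$ distinct roots, so we have enough. Thus $O(\log n)$ windows, at $O(n)$ products each, cover the spectrum. Choosing their widths adaptively saves a further factor of $\log\log n$.

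\subsection{Paper Outline}

\noindent\textbf{Section \ref{sec:prelim}: Preliminaries.} We fix the model and state the facts that we cite.

\smallskip\noindent\textbf{Section \ref{sec:windows}: Spectral Windows via Delayed Deflation.} We construct and analyze the main primitive, over an arbitrary field.

\smallskip\noindent\textbf{Section \ref{sec:hist}: Characteristic Polynomials via Spectral Windows.} We prove Theorem \ref{thm:main}.

\smallskip\noindent\textbf{Section \ref{sec:finite}: Small Characteristic via Power Residues.} We prove Theorem \ref{thm:finite}.

\smallskip\noindent\textbf{Section \ref{sec:apps}: Applications and Lower Bound.} We derive runtimes for sparse inputs and show that $n$ products are needed.

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Model and Notation:} An operation is an arithmetic operation or zero test in $\K$, a random draw, or an operation on $O(\log n)$-bit integers. Storage counts field elements and such integers, excluding the black box. Logarithms are base $2$, $n\ge16$, and $\tilde O$ hides powers of $\log n$. We write $\nnz(\bv A)$ for the number of nonzero entries of $\bv A$. Our algorithms abort if an earlier random failure would cause an invalid step or a violation of their resource bounds.

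\medskip\noindent\textbf{Polynomials:} Polynomials of degree $n$ can be multiplied in $\Mul(n)=O(n\log n\log\log n)$ operations and $O(n)$ storage \cite{CK91,GG13}. A Hankel matrix with at most $n$ rows and columns can be applied to a vector with one such multiplication. For monic $f$, let $\rev f=x^{\deg f}f(1/x)=\prod_\lambda(1-\lambda x)$, where $\lambda$ ranges over the roots of $f$ in an algebraic closure, with multiplicity. The map $\rev$ is multiplicative, and
\begin{equation}\label{eq:newton}
-x\,\frac{(\rev f)'}{\rev f}=\sum_{k\ge1}p_k(f)\,x^k,\qquad\text{where } p_k(f)=\sum_\lambda\lambda^k .
\end{equation}

\medskip\noindent\textbf{Invariant Factors:} Let $f_1,\dots,f_n$ be the monic invariant factors of $z\bv I-\bv A$, including those equal to $1$, ordered so that $f_{i+1}\mid f_i$. They do not change under field extension. Define heads, tails and windows by
\[
H_s=f_1\cdots f_s,\qquad T_s=f_{s+1}\cdots f_n,\qquad W_{s,s'}=f_{s+1}\cdots f_{s'}=H_{s'}/H_s .
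\]
Thus $\chi_{\bv A}=H_sT_s$. We use two standard consequences of the Smith normal form.

\begin{fact}\label{fact:smith}
(a) $T_s$ is the monic gcd of the minors of $z\bv I-\bv A$ of order $n-s$, and it divides all minors of higher order.

(b) Let $\bv P\in\K[z]^{m\times m}$ have monic determinant, and let $g$ be the monic gcd of its minors of order $m-1$. Then $\K[z]^m/\bv P\,\K[z]^m$ has dimension $\deg\det\bv P$ over $\K$, and multiplication by $z$ on this space has minimal polynomial $\det\bv P/g$.
\end{fact}

\noindent\textbf{Black Box Algorithms:} We use Wiedemann's method in two forms.

\begin{fact}[\cite{Wie86,KP91}]\label{fact:wied}
Let $\bv B\in\K^{N\times N}$. Each of the following takes $O(N)$ products with $\bv B$, $O(N^2)$ further operations and $O(N)$ storage.

(a) Computing the minimal polynomial of $\bv B$ with probability at least $1-2N/|S|$, using random elements of a finite set $S\subseteq\K$.

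(b) If $\K$ is finite and $\bv B$ is nonsingular, solving a linear system in $\bv B$ with probability at least $1/2$.
\end{fact}

\section{Spectral Windows via Delayed Deflation}\label{sec:windows}

Throughout this section $\K$ is arbitrary, $1\le s\le n$, and $r=s-1$. We allow a general rational filter $a(z)/b(z)$ in place of the delay $z^{-d}$, because Section \ref{sec:finite} needs it.

\subsection{The Deflated Matrix}

\begin{definition}[Filter]
A \emph{filter of order $d\ge1$} for $\bv A$ is a pair $a,b\in\K[z]$ such that $b$ is monic of degree $d$, $\deg a<d$, and $\gcd(a,\,b\chi_{\bv A})=1$. The pair $(1,z^d)$ is always a filter, and we call it the \emph{delay} of order $d$.
\end{definition}

Let $\bv U_{ij}=u_{i+j}$ and $\bv V_{ij}=v_{i+j}$ be $n\times r$ Hankel matrices, and let $\bv Y=\diag(y_1,\dots,y_r)$. Write $\theta=(u,v,y)$ for these $O(n)$ parameters. Given a filter, define
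\[
\bv P=\begin{pmatrix}z\bv I_n-\bv A&-\bv U\\ -a(z)\,\bv Y\bv V^T&b(z)\,\bv I_r\end{pmatrix},\qquad N=n+rd .
\]
In each row of $\bv P$, the diagonal entry is monic in $z$ and has larger degree than all other entries. So every principal minor of $\bv P$ is monic in $z$, and $\det\bv P$ has degree $N$.

Let $\mathcal X$ be the $N$-dimensional space of pairs $(\bv x,\boldsymbol\xi)$, where $\bv x\in\K^n$ and $\boldsymbol\xi$ is a vector of $r$ polynomials of degree less than $d$. Let $\bv c\in\K^r$ denote the coefficient of $z^{d-1}$ in $\boldsymbol\xi$. The \emph{deflated matrix} is the linear map $\bv B:\mathcal X\to\mathcal X$ given by
\begin{equation}\label{eq:B}
\bv B(\bv x,\boldsymbol\xi)=\big(\bv{Ax}+\bv{Uc},\ \ z\boldsymbol\xi-b\,\bv c+a\,\bv Y\bv V^T\bv x\big).
\end{equation}
Applying $\bv B$ costs one product with $\bv A$ and $O(\Mul(n)+rd)$ operations. Its entries in the monomial basis are polynomials of degree at most $2$ in $\theta$.

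\begin{lemma}[Linearization]\label{lem:lin}
The minimal polynomial of $\bv B$ is $\det\bv P/g$, where $g$ is the monic gcd of the minors of $\bv P$ of order $n+r-1$.
\end{lemma}
\begin{proof}
Work in the quotient $\mathcal Q=\K[z]^{n+r}/\bv P\,\K[z]^{n+r}$. The two block columns of $\bv P$ give the relations
\[
(z\bv x,\bv 0)\equiv(\bv{Ax},\,a\bv Y\bv V^T\bv x),\qquad(\bv 0,b\,\bv c)\equiv(\bv{Uc},\bv 0).
\]
Hence $z\cdot(\bv x,\boldsymbol\xi)\equiv\bv B(\bv x,\boldsymbol\xi)$ on $\mathcal X$. The image of $\mathcal X$ in $\mathcal Q$ is therefore closed under multiplication by $z$. It contains the standard generators, so it is all of $\mathcal Q$. Both spaces have dimension $N$, so $\mathcal X\to\mathcal Q$ is an isomorphism that takes $\bv B$ to multiplication by $z$. Now apply Fact \ref{fact:smith}(b).
\end{proof}

\subsection{The Effect of Deflation}

We show that, for random $\theta$, the minimal polynomial of $\bv B$ omits exactly the tail $T_s$. The proof needs just one property of Hankel matrices.

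\begin{lemma}[Independence of Hankel Minors]\label{lem:hankel}
Treat the $u_k$ as indeterminates. The minors $\det\bv U_I$, where $I$ ranges over the sets of $r$ rows of $\bv U$, are linearly independent over $\K$.
\end{lemma}
\begin{proof}
Order monomials lexicographically, with $u_k>u_l$ when $k>l$. Let $I=\{i_1<\dots<i_r\}$. The largest variable in $\bv U_I$ is $u_{i_r+r}$, and it occurs only in the bottom right corner. By induction, the leading monomial of $\det\bv U_I$ is $u_{i_1+1}u_{i_2+2}\cdots u_{i_r+r}$, with coefficient $1$. These indices are strictly increasing, so the monomial determines $I$. Polynomials with distinct leading monomials are linearly independent.
\end{proof}

\begin{lemma}[Deflation]\label{lem:deflate}
Choose the entries of $\theta$ independently and uniformly from a finite set $S\subseteq\K$. With probability at least $1-N^2/|S|$, the minimal polynomial of $\bv B$ is $\det\bv P/T_s$.
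\end{lemma}
\begin{proof}
Call a minor of $\bv P$ of order $n+r-1$ a \emph{cofactor}.

\emph{Step 1: $T_s$ divides every cofactor, for every $\theta$.} A cofactor has at most $r$ rows and at most $r$ columns outside the block $z\bv I-\bv A$. Laplace expansion along these rows and columns writes it as a polynomial combination of minors of $z\bv I-\bv A$ of order at least $(n+r-1)-2r=n-s$. Each of these is divisible by $T_s$, by Fact \ref{fact:smith}(a).

In the next two steps the entries of $\theta$ are indeterminates. Let $g$ be the gcd of the cofactors in the unique factorization domain $\K[\theta,z]$. It divides $\det\bv P$, so we may take it to be monic in $z$. By Gauss's lemma it is also the gcd of the cofactors in $\K(\theta)[z]$.

\emph{Step 2: $g$ lies in $\K[z]$ and is coprime to $a$.} The variable $y_k$ occurs only in row $n+k$. Deleting row and column $n+k$ gives a cofactor that is free of $y_k$. This cofactor is a principal minor, so it is nonzero. Hence its divisor $g$ is free of $y_k$, and this holds for every $k$. Setting $y=0$ now leaves $g$ unchanged and turns $\det\bv P$ into $\chi_{\bv A}b^r$. So $g$ divides $\chi_{\bv A}b^r$, which is a nonzero element of $\K[z]$ coprime to $a$.

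\emph{Step 3: $g=T_s$.} Since $g\in\K[z]$, it divides the coefficient of each monomial in $\theta$ in each cofactor. Fix $i,j\le n$, and consider the cofactor that deletes row $i$ and column $j$. By multilinearity in the last $r$ rows, its coefficient of $y_1\cdots y_r$ is the same determinant with $\bv Y$ replaced by $\bv I$ and the block $b\bv I_r$ replaced by zero. Expanding along the last $r$ columns and the last $r$ rows, we find that this coefficient is
\[
a^r\sum_{\substack{|I|=r\\ i\notin I}}\ \sum_{\substack{|J|=r\\ j\notin J}}\pm\det\bv U_I\,\det\bv V_J\ \Delta_{I\cup\{i\},\,J\cup\{j\}}.
\]
Here $\Delta_{I',J'}\in\K[z]$ is the minor of $z\bv I-\bv A$ that deletes rows $I'$ and columns $J'$. The variables $u$ and $v$ are disjoint, so Lemma \ref{lem:hankel} shows that the products $\det\bv U_I\det\bv V_J$ are linearly independent over $\K$. They remain independent over the ring $\K[z]/(g)$. Thus $g$ divides each $a^r\Delta_{I\cup\{i\},J\cup\{j\}}$, and by Step 2 it divides each $\Delta_{I\cup\{i\},J\cup\{j\}}$. As $i,j,I,J$ vary, these are all the minors of order $n-s$. Hence $g\mid T_s$, and Step 1 gives equality.

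\emph{Step 4: Specialization.} Let $\nu=N-\deg T_s$. By Lemma \ref{lem:lin}, applied over the field $\K(\theta)$, the matrices $\bv I,\bv B,\dots,\bv B^{\nu-1}$ are linearly independent over $\K(\theta)$. Write them as the columns of an $N^2\times\nu$ matrix. Some minor of order $\nu$ is then a nonzero polynomial in $\theta$, of degree at most $2(0+1+\dots+(\nu-1))\le N^2$. By the Schwartz--Zippel lemma it is nonzero at the random $\theta$ with probability at least $1-N^2/|S|$. In that case the minimal polynomial of $\bv B$ has degree at least $\nu$. By Step 1 and Lemma \ref{lem:lin} it divides $\det\bv P/T_s$, which is monic of degree $\nu$. So the two are equal.
\end{proof}

\subsection{Overall Cost of a Window}

\begin{theorem}[Filtered Heads]\label{thm:head}
Let $(a,b)$ be a filter of order $d$, and let $N=n+(s-1)d$. Using $O(N)$ products with $\bv A$, $O(N\,\Mul(N))$ further operations, and $O(N)$ storage besides the filter, we can compute a monic polynomial $\mu$ such that the following hold with probability at least $1-3N^2/|S|$.
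\begin{enumerate}
\item[(i)] $\deg\mu=\deg H_s+(s-1)d$.
\item[(ii)] $\mu\equiv b^{s-1}H_s\pmod a$.
\item[(iii)] If the filter is the delay, then $\rev\mu\equiv\rev H_s\pmod{x^{d+1}}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose $\theta$ at random and apply Fact \ref{fact:wied}(a) to $\bv B$. The costs follow from \eqref{eq:B}. By Lemma \ref{lem:deflate}, the output satisfies $\mu T_s=\det\bv P$, except with probability $(N^2+2N)/|S|\le3N^2/|S|$. Comparing degrees gives (i).

Modulo $a$, the matrix $\bv P$ is block triangular, so $\mu T_s\equiv b^rH_sT_s$. The tail $T_s$ divides $\chi_{\bv A}$ and is therefore invertible modulo $a$. This gives (ii).

For (iii), work with formal Laurent series in $1/z$, where $(z\bv I-\bv A)^{-1}=\sum_{k\ge0}\bv A^kz^{-k-1}$. Taking a Schur complement,
\[
\det\bv P=\chi_{\bv A}\cdot\det\!\big(z^d\bv I_r-\bv Y\bv V^T(z\bv I-\bv A)^{-1}\bv U\big)=z^{rd}\chi_{\bv A}\cdot\big(1+O(z^{-d-1})\big).
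\]
Hence $\mu=z^{rd}H_s\cdot(1+O(z^{-d-1}))$. Divide by $z^{\deg\mu}$ and put $x=1/z$.
\end{proof}

\begin{corollary}[Spectral Windows]\label{cor:window}
Let $1\le s<s'\le n$. Two calls to Theorem \ref{thm:head} with the delay of order $d$, if both succeed, give $\deg W_{s,s'}$ and $\rev W_{s,s'}\bmod x^{d+1}$. In particular, two calls with $N\le2n$ give $f_{s+1}$.
\end{corollary}
\begin{proof}
Call the theorem for $s$ and for $s'$. Subtract the degrees of the two heads, and divide the two power series, which have constant term $1$. For the last claim take $s'=s+1$ and $d=\lfloor n/(s+1)\rfloor$. Then $W_{s,s'}=f_{s+1}$ has degree at most $d$ by \eqref{eq:markov}, so we obtain all of its coefficients.
\end{proof}

\section{Characteristic Polynomials via Spectral Windows}\label{sec:hist}

We now recover each window from its leading coefficients and bound the number of windows.

\subsection{Recovering a Window from Its Traces}

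\begin{lemma}[Window Recovery]\label{lem:recover}
Let $\K$ have characteristic $0$ or greater than $n$. Let $W\in\K[z]$ be monic of degree at most $n$, with at most $D\le n$ distinct roots in an algebraic closure. Given $\deg W$ and $\rev W\bmod x^{2D+1}$, we can compute $W$ in $O(n^2)$ operations and $O(n)$ storage.
\end{lemma}
\begin{proof}
Equation \eqref{eq:newton} gives $p_1(W),\dots,p_{2D}(W)$. The sequence $(p_k(W))_{k\ge1}$ is a linear combination of at most $D$ geometric sequences. It therefore satisfies a linear recurrence of order at most $D$ over the closure, and hence also over $\K$. The Berlekamp--Massey algorithm finds the minimal recurrence from the first $2D$ terms. Use it to extend the sequence up to $k=\deg W$.

Write $\rev W=\sum_kw_kx^k$, where $w_0=1$. By \eqref{eq:newton} again,
\[
k\,w_k=-\sum_{j=1}^kp_j(W)\,w_{k-j}.
\]
Since $1,\dots,n$ are invertible in $\K$, this determines $w_1,\dots,w_{\deg W}$ in turn.
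\end{proof}

\subsection{The Exact Histogram}

A window that starts after index $s$ has at most $D=\deg f_{s+1}$ distinct roots, wherever it ends. It needs a delay of order $2D$. Algorithm \ref{algo:dummy} makes each window as wide as a deflated matrix of dimension $O(n)$ permits.

\begin{algorithm}[ht]
\caption{Exact Spectral Histogram}\label{alg:main}\label{algo:dummy}
\textbf{Input:} A black box for $\bv A\in\K^{n\times n}$ and a sample set $S\subseteq\K$.\\
\textbf{Output:} The characteristic polynomial $\chi_{\bv A}$.
\begin{algorithmic}[1]
\State Set $s=1$ and compute $H=f_1$ by Fact \ref{fact:wied}(a).
\While{$s<n$} \Comment{Invariant: $H=H_s$.}
\State Compute $f_{s+1}$ by Corollary \ref{cor:window}. Let $D=\deg f_{s+1}$. If $D=0$, leave the loop.\label{line:f}
\State Set $s'=\min\{n,\lceil2n/D\rceil\}$.
\State Compute $W=W_{s,s'}$ by Corollary \ref{cor:window} with $d=2D$, followed by Lemma \ref{lem:recover}.\label{line:W}
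\State Replace $H$ by $HW$ and $s$ by $s'$.
\EndWhile
\State \Return $H$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Number of Windows]\label{lem:count}
If all subroutine calls succeed, line \ref{line:W} is executed $O(\log n/\log\log n)$ times.
\end{lemma}
\begin{proof}
Suppose that it is executed $L+1$ times, where $L\ge1$. Let $1=s_0,s_1,\dots,s_L<n$ and $D_0,\dots,D_L$ be the values of $s$ and $D$ in these executions, and put $s_{-1}=0$. For $k<L$ we have $s_{k+1}<n$, so \eqref{eq:markov} gives
\[
s_{k+1}\ge 2n/D_k\ge2s_k .
\]
Moreover $\deg f_i\ge D_k$ whenever $i\le s_k$. Therefore
\[
n=\sum_{i=1}^n\deg f_i\ \ge\ \sum_{k=0}^{L-1}(s_k-s_{k-1})D_k\ \ge\ \sum_{k=0}^{L-1}\frac{s_k}{2}\cdot\frac{2n}{s_{k+1}} .
\]
So the $L$ ratios $s_k/s_{k+1}$ have sum at most $1$. Their product is $1/s_L>1/n$. The inequality of arithmetic and geometric means gives $L^L<n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
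Suppose first that all calls succeed. By \eqref{eq:markov}, $s'>s$ in each iteration. Each of $f_{s+1},\dots,f_{s'}$ divides $f_{s+1}$, so $W_{s,s'}$ has at most $D$ distinct roots and Lemma \ref{lem:recover} applies. The invariant $H=H_s$ is thus maintained. The loop ends when $s=n$ or $f_{s+1}=1$, and in both cases $H_s=\chi_{\bv A}$.

The calls in line \ref{line:f} have $N\le2n$. In line \ref{line:W} we have $s-1<s'-1<2n/D$ and $d=2D$, so $N\le5n$. Each call therefore uses $O(n)$ products, $O(n\,\Mul(n))$ operations and $O(n)$ storage, and fails with probability at most $75n^2/|S|$. The remaining work in an iteration takes $O(n^2)$ operations. Only a constant number of polynomials of degree $O(n)$ are kept between calls.

By Lemma \ref{lem:count} there are $O(\log n/\log\log n)$ calls, which gives the stated costs. Each call uses fresh randomness. A union bound over the calls of a correct execution bounds the failure probability by $O(n^2\log n/|S|)$, which is at most $\delta$ for large enough $C$.
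\end{proof}

\section{Small Characteristic via Power Residues}\label{sec:finite}

The characteristic entered only through Lemma \ref{lem:recover}. In characteristic $p$, power sums see multiplicities only modulo $p$. Over a finite field we instead choose a filter that vanishes at many points, which gives the values of a window at all of these points at once. The power residue classes of the values then reveal the multiplicities modulo small primes other than $p$. We need Weil's bound on character sums.

\begin{fact}[{\cite[Theorem 5.41]{LN97}}]\label{fact:weil}
Let $\psi$ be a multiplicative character of $\F_Q$ of order $\ell>1$, with $\psi(0)=0$. Let $h\in\F_Q[z]$ be monic and not an $\ell$th power, with at most $D$ distinct roots in an algebraic closure. Then $\big|\sum_{c\in\F_Q}\psi(h(c))\big|\le(D-1)\sqrt Q$.
\end{fact}

Let $C$ be a large constant, and let $\mathcal L$ be the set of primes in $[5,C\log n]$ that do not divide $q$. By Chebyshev's estimate, their product exceeds $n$. For $\ell\in\mathcal L$, let $e=O(\log n)$ be the least multiple of $\ell-1$ that is at least $C\log n$, and put $Q=q^e$. Then $Q\ge n^C$, and $\ell\mid Q-1$ by Fermat's little theorem.

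Standard randomized algorithms \cite{GG13} construct $\F_Q$ and an element $\zeta$ of order $\ell$ in $\tilde O(\log q)$ operations. A product of $\bv A$ with a vector over $\F_Q$ costs $e$ products over $\F_q$. Define the homomorphism $\ind:\F_Q^\times\to\F_\ell$ by
\[
c^{(Q-1)/\ell}=\zeta^{\ind c}.
\]
It can be evaluated in $\tilde O(\log q)$ operations.

\begin{lemma}[Multiplicities Modulo $\ell$]\label{lem:modl}
Let $s,s',D$ be as in line \ref{line:W} of Algorithm \ref{alg:main}. Suppose that we know the distinct monic irreducible factors $g_1,\dots,g_k\in\F_q[z]$ of $f_{s+1}$, and write $W_{s,s'}=\prod_jg_j^{m_j}$. For $\ell\in\mathcal L$, we can compute all $m_j\bmod\ell$ with failure probability at most $n^{-4}$, using $O(n\log^2n)$ products with $\bv A$, $\tilde O(n^2\log q)$ further operations and $\tilde O(n)$ storage.
\end{lemma}
\begin{proof}
\emph{Evaluating the window.} Let $t=2D+\lceil C\log n\rceil$, and draw $c_1,\dots,c_t$ independently and uniformly from $\F_Q$. Let $\mathcal E$ be the event that no $c_i$ is a root of $z\chi_{\bv A}$. It fails with probability at most $t(n+1)/Q$. On $\mathcal E$, the polynomials $a=\prod_i(z-c_i)$ and $b=z^{t+1}$ form a filter.

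Apply Theorem \ref{thm:head} over $\F_Q$ with this filter and with $S=\F_Q$, for both $s$ and $s'$. Since $s'-1<2n/D$, both calls have $N=O(n\log n)$. They use $O(eN)=O(n\log^2n)$ products over $\F_q$. By part (ii) of the theorem, $H_s(c_i)=\mu(c_i)/b(c_i)^{s-1}$, and likewise for $s'$. This gives the nonzero values $W_{s,s'}(c_i)$. Taking indices, we obtain a linear system over $\F_\ell$:
\begin{equation}\label{eq:system}
\bv G\bv m=\boldsymbol\beta,\qquad\bv G_{ij}=\ind g_j(c_i),\qquad\beta_i=\ind W_{s,s'}(c_i).
\end{equation}

\emph{The solution is unique.} Fix a nonzero $\bv x\in\{0,\dots,\ell-1\}^k$, and let $h_{\bv x}=\prod_jg_j^{x_j}$. On $\mathcal E$ we have $(\bv{Gx})_i=\ind h_{\bv x}(c_i)$. The $g_j$ are separable and pairwise coprime. So $h_{\bv x}$ has at most $D$ distinct roots, and the multiplicity of one of them is not divisible by $\ell$. In particular, $h_{\bv x}$ is not an $\ell$th power.

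On $\F_Q^\times$, the indicator function of $\ind=0$ is the average of the $\ell$ characters whose order divides $\ell$. Applying Fact \ref{fact:weil} to the nontrivial ones, we get
\[
\Pr_c\big[h_{\bv x}(c)\ne0\text{ and }\ind h_{\bv x}(c)=0\big]\le\frac1\ell+\frac D{\sqrt Q}\le\frac2\ell\le\ell^{-1/2}.
\]
There are fewer than $\ell^k\le\ell^D$ choices of $\bv x$. Hence the probability that $\mathcal E$ holds and $\bv G$ has a nonzero kernel is at most $\ell^{D-t/2}\le n^{-C}$.

\emph{Solving the system.} The matrix $\bv G$ may be too large to store, but it has a fast black box. To compute $\bv{Gx}$, form $h_{\bv x}$, which has degree less than $\ell D$, evaluate it at $c_1,\dots,c_t$, and take indices. With product trees and fast multipoint evaluation \cite{GG13}, this takes $\tilde O(n\log q)$ operations and $\tilde O(n)$ storage.

Let $\bv Z$ be a uniformly random $k\times t$ Hankel matrix over $\F_\ell$. For a fixed nonzero vector $\bv w$, the vector $\bv{Zw}$ is uniform in $\F_\ell^k$. Indeed, the last nonzero coordinate of $\bv w$ brings a new independent entry of $\bv Z$ into each successive coordinate of $\bv{Zw}$. If $\bv G$ has trivial kernel, a union bound over the lines in $\F_\ell^k$ shows that $\bv{ZG}$ is singular with probability less than $1/(\ell-1)\le1/4$.

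Run Fact \ref{fact:wied}(b) on $\bv{ZGm}=\bv Z\boldsymbol\beta$, and check the answer against \eqref{eq:system}. One attempt costs $\tilde O(n^2\log q)$ operations and succeeds with probability at least $3/8$. Make $\lceil C\log n\rceil$ independent attempts. For large $C$, all the failure probabilities in this proof sum to at most $n^{-4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Run Algorithm \ref{alg:main}, computing $f_1$ and each $f_{s+1}$ over one of the fields $\F_Q$. These steps work in any characteristic, and their results lie in $\F_q[z]$.

Replace line \ref{line:W} as follows. Factor $f_{s+1}$ over $\F_q$ by the Cantor--Zassenhaus algorithm, which takes $\tilde O(n^2\log q)$ operations and $\tilde O(n)$ storage for failure probability $n^{-4}$ \cite{GG13}. Apply Lemma \ref{lem:modl} for each $\ell\in\mathcal L$. Since $0\le m_j\le n<\prod_{\ell\in\mathcal L}\ell$, the Chinese remainder theorem gives each $m_j$, and hence $W_{s,s'}$.

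Lemma \ref{lem:count} does not depend on the characteristic. So there are $O(\log n)$ windows, each with $O(\log n)$ primes. This gives the stated costs, and a union bound gives the success probability.
\end{proof}

\section{Applications and Lower Bound}\label{sec:apps}

\subsection{Sparse Matrices and Graphs}

\begin{corollary}[Sparse Inputs]\label{cor:sparse}
Let $\K$ have characteristic zero, or be a finite field with $n^{O(1)}$ elements. The following can be computed with probability at least $1-1/n$.
\begin{enumerate}
\item[(a)] The characteristic polynomial of $\bv A\in\K^{n\times n}$, in $\tilde O(n\cdot\nnz(\bv A)+n^2)$ operations.
\item[(b)] The polynomial $\det(z^k\bv I+\sum_{j<k}z^j\bv A_j)$, in $\tilde O(nk(m+nk))$ operations. Here $k\le n^{O(1)}$, and the matrices $\bv A_j\in\K^{n\times n}$ have $m$ nonzero entries in total.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), a product costs $O(\nnz(\bv A)+n)$ operations, and we apply Theorem \ref{thm:main} or Theorem \ref{thm:finite}. The polynomial in (b) is the characteristic polynomial of the block companion matrix. That matrix has dimension $nk$ and at most $m+nk$ nonzero entries.
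\end{proof}

For example, take a graph with $n$ vertices and $m\ge n$ edges, and a prime $p\le n^{O(1)}$. Applying part (a) to the adjacency matrix and then using \eqref{eq:newton}, we obtain the numbers of closed walks of all lengths up to $n$, modulo $p$, in $\tilde O(nm)$ time. Applying it to the negated Laplacian gives, in the same time, the number modulo $p$ of rooted spanning forests with $k$ trees, for every $k$.

\subsection{Optimality of the Number of Products}

\begin{lemma}[Folklore]
Consider a randomized algorithm that makes fewer than $n$ products with a matrix $\bv A\in\F_q^{n\times n}$. For some $\bv A$, it outputs $\tr(\bv A)$ with probability at most $1/q$.
\end{lemma}
\begin{proof}
Draw $\bv A$ uniformly, and condition on the algorithm's random choices and on the answers that it receives. The queries span a proper subspace, and $\bv A$ is uniform on the affine space of matrices with the observed action on that subspace. Let $\bv w\ne\bv 0$ satisfy $\bv w^T\bv x=0$ for every query $\bv x$, and choose $\bv u$ with $\bv w^T\bv u=1$. Adding $c\,\bv u\bv w^T$ preserves the affine space and adds $c$ to the trace. So the trace is conditionally uniform on $\F_q$, and the average success probability is at most $1/q$.
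\end{proof}

Since the trace is, up to sign, a coefficient of $\chi_{\bv A}$, only logarithmic factors can be saved in the number of products over finite fields. Whether the factor $\log n/\log\log n$ in Theorem \ref{thm:main} can be removed remains open. We also do not know how to compute the whole Frobenius form at this cost, because our algorithm finds the product of the invariant factors in a window but not the individual factors.

\end{document}
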